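\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\id}{{\rm id}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Ocal}{{\cal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}
\newcommand{\remark}[1]{\medskip\noindent{\bf Remark#1:}}
\newcommand{\qed}{\hfill$\Box$}

\title{Bogomolov's inequality and the second homotopy group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a restriction theorem for polystable sheaves on a complex projective
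manifold $X$ in which the curve may be any Riemann surface mapped continuously
to $X$. Applied to spheres, it strengthens Bogomolov's inequality uniformly in
the rank $r$: the discriminant is at least a constant times $r^2$ times the
distance from $c_1/r$ to the group of classes that are integral on $\pi_2(X)$.
If $\pi_1(X)$ is good in Serre's sense and has infinite profinite completion,
then this bound is optimal at every slope, up to a constant factor. As a
consequence, for good fundamental groups the Hurewicz map determines the slopes
at which Bogomolov's inequality is asymptotically sharp.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq 2$ with an
ample divisor $H$. To a torsion free sheaf $E$ of rank $r$ we attach its total
slope and its normalized discriminant,
$$\nu(E)=\frac{c_1(E)}{r}\in N:=\NS(X)\otimes\RR, \qquad
\delta(E)=\frac{(2rc_2(E)-(r-1)c_1(E)^2).H^{n-2}}{2r^2}\,.$$
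Bogomolov's inequality \cite{Bog} says that $\delta(E)\geq0$ when $E$ is
$\mu$-semistable. We ask how far this is from the truth. The answer is encoded in
the function
$$\delta(\nu):=\lim_{\varepsilon\to0}\ \inf\{\delta(E)\mid E\mbox{ semistable},\
|\nu(E)-\nu|<\varepsilon\}\ \in[0,\infty],$$
where sheaves of all ranks compete.

Dr\'ezet and Le Potier \cite{DL} computed this function for $\PP^2$. A one
variable version, the Le Potier function, governs the geometric Bridgeland
stability conditions of a surface (\cite{FLZ}, \cite{Del}). It is known for
abelian surfaces, for K3 surfaces and for several rational surfaces, and there
are bounds for some complete intersections (see \cite{Li} and the references in
\cite{Del}). Lahoz and Rojas \cite[Example 2.12]{LR} showed that Bogomolov's bound
is attained along a polarization pulled back from the Albanese variety. Dell
\cite{Del} extended this to free quotients.

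We show that, on a large class of varieties of any dimension, homotopy theory
determines $\delta$ up to a constant factor. Put
$$\Lambda:=\{\nu\in N\mid \langle\nu,s\rangle\in\ZZ
\mbox{ for all } s\in\pi_2(X)\}.$$
We say that a group $\pi$ has {\em property} (G) if every class in
$H^2(\pi,\ZZ/m)$, for every $m\geq1$, vanishes on some subgroup of finite index.
Groups that are good in the sense of Serre \cite[I, \S2.6]{Ser} have this
property. Among them are finite groups, polycyclic groups, fundamental groups of
products of curves and of Kodaira fibrations, and all groups commensurable with
these.

\medskip\noindent{\bf Main Theorem.} {\em
\begin{enumerate}
\item There is a constant $c>0$, depending only on $(X,H)$, such that every
semistable sheaf $E$ satisfies $\delta(E)\geq c\cdot\dist(\nu(E),\Lambda)$.
\item If $\pi_1(X)$ has property {\rm(G)}, then $\delta(\nu)=0$ if and only if
$\nu\in\Lambda$.
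\item If in addition the algebraic fundamental group of $X$ is infinite, then
there is a constant $C$ such that
$$c\cdot\dist(\nu,\Lambda)\leq\delta(\nu)\leq C\cdot\dist(\nu,\Lambda)
\qquad\mbox{for all }\nu\in N.$$
\end{enumerate}}

Our starting point is an estimate of Hein. In step 7 of the proof of
\cite[Theorem 2.1]{Hei}, he bounds the instability of a semistable rank two bundle
on a general hyperplane section by the square root of its discriminant. Langer
\cite[Theorem 3.1]{Lan} proved such a bound in every rank. In theorem \ref{res} we
obtain an estimate of the same shape for curves that need not be algebraic. In
particular we may restrict to spheres, even if $X$ contains no rational curve.
A bundle on a sphere whose slope is not an integer is unstable by a definite
amount. This gives part (1), see theorem \ref{sphere}.

The proof combines the Hermitian--Einstein metrics of Bando and Siu \cite{BS} with
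the Atiyah--Bott inequality \cite{AB}. The idea that bundles of small curvature
are controlled by the fundamental group goes back to Gromov's K-area \cite{Gro};
see also \cite{Lis}. K-area is defined with the supremum of the operator norm of
the curvature. The number $\delta(E)$ controls only a mean over $X$ and over the
eigenvalues.

Part (2) follows by pushing line bundles forward along \'etale covers, a device
familiar from semihomogeneous bundles and used in \cite{Del}. Part (3) rests on
theorem \ref{exist}, which constructs semistable sheaves of small discriminant on
every variety with infinite algebraic fundamental group. We then apply these
results to the Le Potier function. The last section describes what remains true
without property (G).

We do not know whether property (G) can be dropped. Unlike the arguments of Hein
and Langer, ours work only in characteristic zero, and the constants are not
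explicit.

\section{Preliminaries}

Stability always means slope stability with respect to $H$, and semistable sheaves
are torsion free. Replacing $H$ by a multiple rescales $\delta$, so we assume that
$H$ is very ample. We write $\omega$ for the restriction of the Fubini--Study
form, normalized to represent $H$. We fix a Euclidean norm on $N$. On
endomorphisms of a Hermitian vector space we use the norm $|K|^2=\tr(KK^*)$.

The discriminant is $\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2$; the sign is opposite to
the one in \cite{Hei}. We have
\begin{equation}\label{ch}
\delta(E)=\Big(\frac{\nu(E)^2}{2}-\frac{\ch_2(E)}{r}\Big).H^{n-2}.
\end{equation}
The following standard facts will be used.

\begin{enumerate}
\item[(F1)] If $E$ is semistable, then the reflexive hull $E'$ of its
Jordan--H\"older graded sheaf is polystable. It satisfies $\nu(E')=\nu(E)$ and
$\delta(E')\leq\delta(E)$.
\item[(F2)] If $E$ and $F$ are semistable and reflexive, then so are $E^\vee$ and
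$(E\otimes F)^{\vee\vee}$ \cite[Theorem 3.1.4]{HL}. Reflexive sheaves are locally
free outside a set of codimension at least three. Hence, by (\ref{ch}), both $\nu$
and $\delta$ are additive for this product, and $\delta(E^\vee)=\delta(E)$.
\item[(F3)] A polystable reflexive sheaf carries, on its locally free locus, a
Hermitian--Einstein metric with square integrable curvature \cite{BS}.
\item[(F4)] The flat bundle of an irreducible unitary representation of $\pi_1(X)$
is stable, and its rational Chern classes vanish. Inequivalent representations
give non-isomorphic holomorphic bundles \cite{Kob}.
\end{enumerate}

\begin{lemma}\label{subadd}
The function $\delta:N\to[0,\infty]$ is lower semicontinuous and vanishes on the
classes of line bundles. It satisfies $\delta(-\nu)=\delta(\nu)$ and
$\delta(\nu+\nu')\leq\delta(\nu)+\delta(\nu')$. In particular, its zero set $Z$ is
a closed subgroup of $N$, and $\delta$ is invariant under translation by $Z$.
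\end{lemma}
\proof The first sentence follows from the definition. By (F1) it suffices to use
reflexive sheaves in that definition, and then (F2) gives the rest. \qed

\medskip
Let $V$ be a holomorphic bundle of rank $r$ and slope $\mu$ on a compact Riemann
surface. Let $r_j$ and $\mu_j$ be the ranks and slopes of its Harder--Narasimhan
factors. We measure the instability of $V$ by
$$A(V):=\sum_j\frac{r_j}{r}(\mu_j-\mu)^2 .$$

Let $E$ be a polystable reflexive sheaf with a metric as in (F3). Let $g$ be a
smooth map from a compact Riemann surface to the locally free locus of $E$. On a
Riemann surface the $(0,1)$-part of every connection is integrable. Thus the
pullback of the Chern connection makes $g^*E$ a holomorphic bundle. If $g$ is
holomorphic, this is the usual pullback.

\section{Semistable sheaves of small discriminant}

\subsection{The topological restriction theorem}

\begin{theorem}\label{res}
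Let $\Sigma$ be a compact Riemann surface and $f:\Sigma\to X$ a continuous map.
There is a constant $C_f$ with the following property. For every polystable
reflexive sheaf $E$ on $X$, of any rank, there is a smooth map $g$ homotopic to
$f$, with image in the locally free locus of $E$, such that
$$A(g^*E)\leq C_f\cdot\delta(E).$$
\end{theorem}

\proof There are four steps.
\begin{itemize}
\item We express $\delta(E)$ as a curvature integral over $X$ (step 1).
\item We move $f$ in a family that does not depend on $E$, and select a member
that meets little curvature (steps 2 and 3).
\item We bound the instability on this member by its curvature (step 4).
\end{itemize}
The constants $C_1,C_2,C_3$ below do not depend on $E$.

\step{1}
Let $r$ be the rank of $E$, and let $S$ be the locus where $E$ is not locally
free. Let $\Theta$ be $\frac{i}{2\pi}$ times the curvature of the
Hermitian--Einstein metric on $X\setminus S$, and let $\Theta_0$ be its trace free
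part. The Chern form of $\Delta(E)$ is $\eta=-r\,\tr(\Theta_0\wedge\Theta_0)$. The
Einstein condition says that $\Theta_0$ is primitive. Therefore
$$\eta\wedge\omega^{n-2}=\kappa\, r\,|\Theta_0|^2\,\omega^n,$$
where $\kappa>0$ depends only on $n$.

A general two dimensional linear section $Y$ of $X$ misses $S$, and so
$\int_Y\eta=\Delta(E).H^{n-2}$. By Crofton's formula, the average of the currents
$[Y]$ under the unitary group of the ambient projective space is $\omega^{n-2}$.
The form $\eta$ is integrable by (F3), so averaging gives
$\int_X\eta\wedge\omega^{n-2}=\Delta(E).H^{n-2}$. Hence
\begin{equation}\label{energy}
\int_X|\Theta_0|^2\,\omega^n=\frac{2r}{\kappa}\,\delta(E).
\end{equation}

\step{2}
Choose smooth real vector fields $v_1,\ldots,v_m$ that span every tangent space of
$X$. For $t\in\RR^m$ let $\varphi_t$ be the time one flow of $\sum t_jv_j$. For
each $x\in X$ the map $t\mapsto\varphi_t(x)$ is a submersion at $t=0$. Since $X$ is
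compact, there is a closed ball $B$ around $0$ on which all these maps are
submersions. Give $B$ the Lebesgue measure of total mass one.

In local coordinates a submersion is a projection. So Fubini's theorem and the
compactness of $B\times X$ give a constant $C_1$ with
\begin{equation}\label{spread}
\int_B u(\varphi_t(x))\,dt\leq C_1\int_X u\,\omega^n
\end{equation}
for all $x\in X$ and all measurable functions $u\geq0$.

\step{3}
We may assume that $f$ is smooth. Put $g_t=\varphi_t\circ f$. The map
$B\times\Sigma\to X$, $(t,z)\mapsto g_t(z)$, is a submersion, and $S$ has real
codimension at least six. The preimage of $S$ therefore has dimension at most
$m-4$. Hence $g_t(\Sigma)$ misses $S$ for almost all $t$.

Fix an area form $\sigma$ on $\Sigma$ of total area one, and write
$g_t^*\Theta_0=K_t\,\sigma$. Here $K_t$ is a trace free Hermitian endomorphism of
$g_t^*E$. The differentials of the maps $g_t$ are uniformly bounded, so
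$|K_t(z)|^2\leq C_2|\Theta_0|^2(g_t(z))$. We integrate over $B\times\Sigma$ and
apply (\ref{spread}) and (\ref{energy}). This shows that for some $t$ the map
$g=g_t$ avoids $S$ and $K=K_t$ satisfies
\begin{equation}\label{small}
\int_\Sigma|K|^2\sigma\leq C_3\,r\,\delta(E).
\end{equation}

\step{4}
This step is the argument of Atiyah and Bott \cite{AB}. Let
$V_1\subset\cdots\subset V_l=V$ be the Harder--Narasimhan filtration of $V=g^*E$,
and let $P_j$ be the orthogonal projection onto $V_j$. Curvature decreases in
holomorphic subbundles, so $\deg V_j\leq\int_\Sigma\tr(P_j\,g^*\Theta)$.
Subtracting the scalar part of $g^*\Theta$ gives
$$\deg V_j-\mu\,\rk V_j\leq\int_\Sigma\tr(P_jK)\,\sigma .$$
The endomorphism
$$\Psi=\sum_{j<l}(\mu_j-\mu_{j+1})P_j+(\mu_l-\mu)\,\id$$
has the eigenvalue $\mu_j-\mu$ with multiplicity $r_j$. Thus $|\Psi|^2=rA(V)$ at
every point. Since $\tr K=0$ and $\mu_j>\mu_{j+1}$, summation by parts and the
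Cauchy--Schwarz inequality give
\begin{align*}
rA(V)&=\sum_{j<l}(\mu_j-\mu_{j+1})(\deg V_j-\mu\,\rk V_j)\\
&\leq\int_\Sigma\tr(\Psi K)\,\sigma
\ \leq\ \Big(rA(V)\int_\Sigma|K|^2\sigma\Big)^{1/2}.
\end{align*}
By (\ref{small}) we conclude that $A(V)\leq C_3\,\delta(E)$. \qed

\subsection{A stronger Bogomolov inequality}

\begin{theorem}\label{sphere}
For every $s\in\pi_2(X)$ there is a constant $c_s>0$ such that every semistable
sheaf $E$ satisfies
$$\delta(E)\geq c_s\cdot x(1-x),$$
where $x\in[0,1)$ is the fractional part of $\langle\nu(E),s\rangle$.
\end{theorem}
\proof By (F1) we may assume that $E$ is polystable and reflexive. Apply theorem
\ref{res} to a map $\PP^1\to X$ that represents $s$. By Grothendieck's theorem,
$g^*E\cong\bigoplus_{i=1}^r\Ocal(a_i)$. The mean of the integers $a_i$ is
$\mu=\langle\nu(E),s\rangle$. The integers $b_i=a_i-\lfloor\mu\rfloor$ have mean
$x$, and $b_i^2\geq b_i$. Hence
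$$C_f\,\delta(E)\geq A(g^*E)=\frac1r\sum b_i^2-x^2\geq x-x^2. $$
\qed

\begin{corollary}\label{lower}
There is a constant $c>0$ with $\delta(E)\geq c\cdot\dist(\nu(E),\Lambda)$ for all
semistable $E$. Consequently $\delta(\nu)\geq c\cdot\dist(\nu,\Lambda)$ for all
$\nu\in N$, and $Z\subset\Lambda$.
\end{corollary}
\proof Choose $s_1,\ldots,s_k\in\pi_2(X)$ whose classes generate the image of the
Hurewicz map in $H_2(X,\ZZ)$. Pairing with them defines an injective homomorphism
of compact Lie groups $N/\Lambda\to(\RR/\ZZ)^k$. This map is a smooth embedding.
So $\dist(\nu,\Lambda)$ is at most a constant times
$\max_j\dist(\langle\nu,s_j\rangle,\ZZ)$. Now apply theorem \ref{sphere} and the
inequality $x(1-x)\geq\frac12\min(x,1-x)$. \qed

\remark{ 1} The function $x(1-x)$ cannot be improved. On $\PP^1\times\PP^1$ with
$H=\Ocal(1,1)$, the semistable bundle
$\Ocal(1,-1)^{\oplus a}\oplus\Ocal^{\oplus(r-a)}$ has $\delta=x(1-x)$, where
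$x=a/r$.

\remark{ 2} Suppose that a smooth projective curve maps non-constantly to $X$, and
that the image of its fundamental group is finite. Then a finite cover of the curve
lifts to the universal cover of $X$. By Hurewicz's theorem its class is spherical,
so $\Lambda\neq N$. Thus corollary \ref{lower} improves Bogomolov's inequality on
every variety that contains such a curve.

\subsection{Two existence results}

\begin{proposition}\label{cover}
Suppose that $\pi_1(X)$ has property {\rm(G)}. Then every rational point $\nu$ of
$\Lambda$ is the total slope of a semistable vector bundle $E$ with $\delta(E)=0$.
Moreover $Z=\Lambda$.
\end{proposition}
\proof Write $m\nu=c_1(M)$ for a line bundle $M$ and an integer $m\geq1$. Consider
the exact sequence
$$0\to H^2(\pi_1(X),\ZZ/m)\to H^2(X,\ZZ/m)\to\Hom(\pi_2(X),\ZZ/m).$$
As $\nu\in\Lambda$, the reduction of $c_1(M)$ modulo $m$ comes from the group on
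the left. By (G), it vanishes on some finite \'etale Galois cover $p:Y\to X$. So
$c_1(p^*M)=m\lambda$ for some $\lambda\in H^2(Y,\ZZ)$. The class $\lambda$ has type
$(1,1)$, hence $\lambda=c_1(L)$ for a line bundle $L$ on $Y$.

Put $E=p_*L$. Then $p^*E$ is the direct sum of the Galois conjugates of $L$. All of
them have the rational class $p^*\nu$. Therefore $p^*E$ is semistable, with total
slope $p^*\nu$ and vanishing discriminant. It follows that $E$ is semistable,
$\nu(E)=\nu$ and $\delta(E)=0$.

The group $\Lambda$ is a union of rational affine subspaces of $N$, so its rational
points are dense. Since $Z$ is closed, we get $\Lambda\subset Z$. Corollary
\ref{lower} gives the other inclusion. \qed

\medskip
The next theorem does not require property (G).

\begin{theorem}\label{exist}
Suppose that the algebraic fundamental group of $X$ is infinite. Then $\delta$ is
finite everywhere, and there is a constant $C$ such that
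$$|\delta(\nu)-\delta(\nu')|\leq C\,|\nu-\nu'|\qquad\mbox{for all }\nu,\nu'\in N.$$
\end{theorem}

\proof We modify flat bundles of growing rank along one fixed divisor (steps 1 and
2). This yields semistable sheaves of unbounded rank and nonzero degree whose
classes $c_1$ and numbers $\ch_2.H^{n-2}$ stay bounded (step 3). Tensor products then
reach all slopes (steps 4 and 5). The constants $C_0,\ldots,C_3$ below do not
depend on the integer $k$.

\step{1}
The group $\pi_1(X)$ has finite quotients of unbounded order. So it has infinitely
many inequivalent irreducible unitary representations. Let $V_1,V_2,\ldots$ be the
corresponding stable bundles, as in (F4).

Put $M=K_X\otimes\Ocal_X((n+1)H)$. Kodaira vanishing holds with unitary flat
coefficients. Hence $V_j^\vee\otimes M$ is $0$-regular, and therefore globally
generated. Fix a smooth divisor $D\in|H|$. For each $j$ choose a nonzero map
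$\psi_j:V_j\to M|_D$. For $k\geq1$ define
$$V=V_1\oplus\cdots\oplus V_k,\qquad
F=\ker\big((\psi_1,\ldots,\psi_k):V\to M|_D\big).$$
The sheaf $V/F$ is a subsheaf of $M|_D$, and the quotient is supported in
codimension at least two in $X$. Hence
\begin{equation}\label{chF}
c_1(F)=-H,\qquad -\ch_2(F).H^{n-2}\leq C_0:=\ch_2(M|_D).H^{n-2}.
\end{equation}

\step{2} {\em Every nonzero subsheaf of $F$ has negative degree.}

Suppose not. Since $V$ is semistable of degree zero, $F$ then contains a stable
sheaf $G$ of degree zero. Each projection $G\to V_j$ is either zero or an
isomorphism outside codimension two. In the second case $G^{\vee\vee}\cong V_j$.
The $V_j$ are pairwise non-isomorphic, so this case occurs for exactly one $j$.
Thus $G$ is contained in this $V_j$, and agrees with it at the generic point of $D$.
As $G\subset F$, this contradicts $\psi_j\neq0$.

\step{3}
Let $0=G_0\subset G_1\subset\cdots\subset G_l=F$ be the Harder--Narasimhan
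filtration, with factors $F_i=G_i/G_{i-1}$. Put $d=H^n$. By step 2, each $F_i$ has
degree at most $-1$. These degrees add up to $-d$. So $l\leq d$ and
$-d\leq\deg G_i\leq0$.

The class $-c_1(G_i)$ is pseudoeffective. Indeed, if $\rho=\rk G_i>0$, then the
inclusion $G_i\subset V$ gives a nonzero section $\tau$ of
$(\det G_i)^{-1}\otimes\bigwedge^\rho V$. Take a local holomorphic frame of the
first factor and a flat unitary frame of the second. In these frames the functions
$\log|\tau|^2$ are plurisubharmonic. They are the local weights of a singular metric
of semipositive curvature on $(\det G_i)^{-1}$.

The pseudoeffective classes of degree at most $d$ form a compact subset of $N$.
Therefore the classes $c_1(F_i)$ lie in a finite set $\Gamma\subset N$ that does not
depend on $k$. Bogomolov's inequality now gives
$$\ch_2(F_i).H^{n-2}\leq\frac{c_1(F_i)^2.H^{n-2}}{2\,\rk F_i}\leq C_1$$
with $C_1\geq0$. Together with (\ref{chF}), this gives
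$-\ch_2(F_i).H^{n-2}\leq C_2:=C_0+dC_1$ for every $i$.

Let $E_k$ be a factor $F_i$ of maximal rank $r_k$. Then $E_k$ is semistable and
$r_k\geq k/d$. By (\ref{ch}),
$$\delta(E_k)\leq C_3/r_k,\qquad\mbox{where } C_3=C_1+C_2 .$$
After passing to a subsequence, $c_1(E_k)$ is a fixed class $\gamma\in\Gamma$. It
satisfies $\gamma.H^{n-1}<0$.

\step{4}
Fix a real number $t\geq0$. By (F2), the $\lfloor tr_k\rfloor$-th reflexive tensor
power of $E_k^{\vee\vee}$ is semistable. Its normalized discriminant is at most
$C_3t$, and its total slope tends to $t\gamma$ as $k\to\infty$. By lemma
\ref{subadd},
$$\delta(t\gamma)\leq C_3|t|\qquad\mbox{for all }t\in\RR .$$

\step{5}
Let $L$ be a line bundle of degree zero, with class $\lambda\in N$. For
$t=a/r\in[0,1]$, the bundle $L^{\oplus a}\oplus\Ocal_X^{\oplus(r-a)}$ is
semistable. Its total slope is $t\lambda$, and its normalized discriminant is
$-\frac12t(1-t)\,\lambda^2.H^{n-2}$. By lemma \ref{subadd},
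$$\delta(t\lambda)\leq\tfrac12|\lambda^2.H^{n-2}|\cdot|t|
\qquad\mbox{for all }t\in\RR.$$
Since $\gamma$ has nonzero degree, it can be completed to a basis of $N$ by such
classes $\lambda$. Subadditivity gives first $\delta(\nu)\leq C|\nu|$, and then
$|\delta(\nu)-\delta(\nu')|\leq\delta(\nu-\nu')\leq C|\nu-\nu'|$. \qed

\medskip\noindent{\bf Proof of the Main Theorem:}
Part (1) is corollary \ref{lower}, and part (2) is proposition \ref{cover}. For
part (3), apply theorem \ref{exist} with $\nu'$ a point of $\Lambda=Z$ nearest to
$\nu$. \qed

\remark{} Theorem \ref{exist} needs its hypothesis. On $\PP^2$ the function
$\delta$ is discontinuous at $0$ \cite{DL}.

\subsection{Applications}

\begin{corollary}
Suppose that $\pi_1(X)$ has property {\rm(G)}. The following are equivalent:
\begin{enumerate}
\item Bogomolov's inequality is asymptotically sharp at every slope, that is,
$\delta=0$ on $N$;
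\item every rational class in $N$ is the total slope of a semistable vector bundle
$E$ with $\delta(E)=0$;
\item every line bundle on $X$ has degree zero on every element of $\pi_2(X)$.
\end{enumerate}
In particular, these conditions do not depend on the polarization.
\end{corollary}
\proof Condition (3) says that $\Lambda=N$. By proposition \ref{cover}, it is
equivalent to (1) and implies (2). Finally (2) implies (1), because $Z$ is closed.
\qed

\medskip
Now let $X$ be a surface, and let $H$ be any ample divisor. The Le Potier function
of \cite{FLZ} is
$$\Phi_{X,H}(x)=\lim_{\varepsilon\to0}\ \sup\Big\{\frac{\ch_2(E)}{H^2\,\rk E}\ \Big|\
E\mbox{ semistable},\ \Big|\frac{\nu(E).H}{H^2}-x\Big|<\varepsilon\Big\}.$$
Bogomolov's inequality and the Hodge index theorem give $\Phi_{X,H}(x)\leq x^2/2$.
Define the integer $e\geq0$ by $\langle H,\pi_2(X)\rangle=e\ZZ$.

\begin{corollary}\label{LP}
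{\bf (The Le Potier function)}
\begin{enumerate}
\item If $ex\notin\ZZ$, then $\Phi_{X,H}(x)<x^2/2$.
\item If $\pi_1(X)$ has property {\rm(G)} and $ex\in\ZZ$, then
$\Phi_{X,H}(x)=x^2/2$.
\item If the algebraic fundamental group is infinite, then $x^2/2-\Phi_{X,H}(x)$ is
a Lipschitz function on $\RR$.
\end{enumerate}
\end{corollary}
\proof Write $\nu(E)=yH+\beta$ with $\beta.H=0$. By (\ref{ch}),
$$\frac{y^2}{2}-\frac{\ch_2(E)}{H^2\,\rk E}
=\frac{1}{H^2}\Big(\delta(E)-\frac{\beta^2}{2}\Big).$$
The form $-\beta^2$ is positive definite on $H^\perp$. So along any sequence of
semistable sheaves for which the right hand side is bounded, a subsequence of the
classes $\beta$ converges. It follows that
$$\frac{x^2}{2}-\Phi_{X,H}(x)=\frac{1}{H^2}\,\min_{\beta\in H^\perp}
\Big(\delta(xH+\beta)-\frac{\beta^2}{2}\Big),$$
where the minimum exists by lower semicontinuity. This expression vanishes exactly
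when $xH\in Z$. Also, $xH\in\Lambda$ exactly when $ex\in\ZZ$. So (1) and (2) follow
from corollary \ref{lower} and proposition \ref{cover}. Under the hypothesis of
(3), theorem \ref{exist} shows that we take a minimum of uniformly Lipschitz
functions of $x$. \qed

\remark{ 1} Fu, Li and Zhao \cite{FLZ} conjectured that $\Phi_{X,H}$ is
discontinuous at $0$ when $H^1(X,\Ocal_X)=0$. Dell \cite{Del} found
counterexamples among free quotients of products of curves. By part (3), the
conjecture fails for every such surface with infinite algebraic fundamental group,
and for every polarization. This includes all fake projective planes.

\remark{ 2} Spheres that are not algebraic do matter. Let $A$ be an abelian surface
with a very ample divisor $H_A$, and let $h$ be the class of a point on $\PP^1$.
Let $X\subset A\times\PP^1$ be a general member of $|H_A+mh|$, with $m\geq2$. The
$m+1$ coefficients of its equation have no common zero on $A$. So $X\to A$ is
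finite, and $X$ contains no rational curve.

By the Lefschetz theorem, $\pi_1(X)=\ZZ^4$ and
$\pi_2(X)\to\pi_2(A\times\PP^1)=\ZZ$ is onto. For $H=H_A$ we have $e=0$, and we
recover the equality $\Phi_{X,H}(x)=x^2/2$ of \cite{LR}. For $H=H_A+h$ we have
$e=1$, and equality holds only for $x\in\ZZ$. Thus a finite Albanese map does not
by itself make Bogomolov's inequality sharp.

\section{The case of an arbitrary fundamental group}

Property (G) fails for some arithmetic lattices \cite{Rag}. In general we know only
that $Z$ is a closed subgroup of $\Lambda$ that contains the classes of line
bundles. The shape of $\delta$ around $Z$ is nevertheless the same as before.

\begin{theorem}\label{shape}
Suppose that the algebraic fundamental group of $X$ is infinite. Then there is a
seminorm $\|\cdot\|$ on $N$ such that
$$\delta(z+\nu)=\|\nu\|+o(|\nu|)\qquad\mbox{for } z\in Z\mbox{ and }\nu\to0 .$$
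Moreover, there are constants $c,C>0$ with
$$c\cdot\dist(\nu,Z)\leq\delta(\nu)\leq C\cdot\dist(\nu,Z)
\qquad\mbox{for all }\nu\in N.$$
\end{theorem}
\proof Let $0<t<t_0$. Lemma \ref{subadd} and theorem \ref{exist} give
$$\delta(t_0\nu)\leq\lfloor t_0/t\rfloor\,\delta(t\nu)+Ct|\nu| .$$
So $\delta(t\nu)/t$ converges, as $t\to0^+$, to
$\|\nu\|:=\sup_{t>0}\delta(t\nu)/t\leq C|\nu|$. This limit is homogeneous,
symmetric and subadditive. The functions $\nu\mapsto\delta(t\nu)/t$ are uniformly
Lipschitz, so the convergence is uniform on the unit sphere. Since $\delta$ is
invariant under $Z$, the first assertion follows.

The upper bound follows from theorem \ref{exist}. For the lower bound, let $N_0$ be
the kernel of the seminorm. It lies in $Z$, because $\delta(\nu)\leq\|\nu\|$. If $z$
is a point of $Z$ nearest to $\nu$, then $\nu-z$ is orthogonal to $N_0$. On
$N_0^\perp$ the seminorm is a norm. So the first assertion gives the lower bound
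when $\dist(\nu,Z)$ is less than some $\varepsilon>0$. The remaining points form a
compact subset of $N/Z$, on which $\delta$ is continuous and positive. \qed

\medskip
Finally, we show that any proof of $Z=\Lambda$ without property (G) has to settle a
problem in group theory. Fix smooth loops $\gamma_1,\ldots,\gamma_a$ at a base
point, constant near their endpoints. Let $R_1,\ldots,R_b$ be words in these loops
that are contractible in $X$, and let $h_1,\ldots,h_b$ be smooth discs bounding
them. We compose loops in the order that makes holonomy multiplicative. For
$\nu\in N$ with harmonic representative $\alpha$, put $\theta_l=\int h_l^*\alpha$.

\begin{proposition}\label{hyper}
If $\delta(\nu)=0$, then for every $\varepsilon>0$ there are an integer $r\geq1$ and
matrices $U_1,\ldots,U_a\in{\rm U}(r)$ such that
$$|R_l(U_1,\ldots,U_a)-e^{2\pi i\theta_l}\,\id|\leq\varepsilon\sqrt r
\qquad\mbox{for } l=1,\ldots,b.$$
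\end{proposition}
\proof Choose a polystable reflexive sheaf $E$, of rank $r$ say, for which
$\epsilon_E:=\delta(E)+|\nu(E)-\nu|^2$ is small. We use the notation of the proof of
theorem \ref{res}. On $X\setminus S$, the form $\tr(\Theta)/r$ is cohomologous to
the harmonic representative of $\nu(E)$. After adding a scalar one-form to the
connection, we may assume that the two forms are equal. This does not change
$\Theta_0$. By (\ref{energy}),
$$\int_X|\Theta-\alpha\,\id|^2\,\omega^n=O(r\,\epsilon_E).$$
Here and below the implied constants do not depend on $E$.

Apply steps 2 and 3 of that proof to the disjoint union of the discs. We find a
$t\in B$ such that the discs $\varphi_t\circ h_l$ avoid $S$, and such that the
pullback of $\Theta-\alpha\,\id$ to each of them has $L^1$-norm
$O(\sqrt{r\epsilon_E})$. Let $U_j'$ be the holonomy along $\varphi_t\circ\gamma_j$.

Sweep out a disc by a family of based loops. The logarithmic derivative of their
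holonomy is an integral of unitary conjugates of the curvature. The scalar part of
the curvature contributes a scalar factor, and our norm is unitarily invariant.
Hence
$$|R_l(U_1',\ldots,U_a')-e^{2\pi i\theta_l'}\,\id|=O(\sqrt{r\epsilon_E}),
\qquad\theta_l'=\int(\varphi_t\circ h_l)^*\alpha .$$
As $\varphi_t$ is homotopic to the identity, $\varphi_t^*\alpha-\alpha=d\xi$ for a
real one-form $\xi$. By Stokes' theorem, $\theta_l'-\theta_l$ is the integral of
$\xi$ along the loop $R_l$. So the matrices
$U_j=\exp(-2\pi i\int_{\gamma_j}\xi)\,U_j'$ have the required property once
$\epsilon_E$ is small enough. \qed

\remark{} Suppose that the $\gamma_j$ and $R_l$ form a presentation of $\pi_1(X)$,
and that $\nu\in\Lambda$. Then the numbers $e^{2\pi i\theta_l}$ do not depend on the
discs, and they define a central extension of $\pi_1(X)$ by ${\rm U}(1)$.
Proposition \ref{hyper} says that Bogomolov's inequality can be asymptotically
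sharp at $\nu$ only if this extension has approximate representations in the
normalized Hilbert--Schmidt norm, with ${\rm U}(1)$ acting by scalars. This is the
kind of approximation that defines hyperlinear groups. For rational $\nu$,
property (G) provides exact representations.

\end{document}
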